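\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{{\mathbb R}}
\def\ocM{{\overline{\mathcal M}}}
\def\LF{{\rm LF}}
\def\SLE{{\rm SLE}}
\def\sD{{\mathsf D}}
\def\sS{{\mathsf S}}
\def\sW{{\mathsf W}}
\def\sN{{\mathsf N}}
\def\p{{\partial}}
\def\const{{\rm const}}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}

\title{Witten's intersection numbers from Polyakov's path integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We compute Polyakov's path integral for Liouville gravity coupled to matter of
central charge $-2$ on bordered surfaces of every genus. Up to a normalizing
constant in each topological type, it is a generating function for all
intersection numbers of $\psi$-classes on moduli spaces of curves, in agreement
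with Distler's identification of this model with topological gravity.
\end{abstract}

\section{Introduction}

Let $\psi_1,\dots,\psi_n$ be the cotangent line classes on the moduli space
$\ocM_{g;n}$ of stable curves, where $n\ge1$ and $\chi=2-2g-n<0$. We collect their
intersection numbers in the polynomial
\begin{equation}\label{F}
F_{g;n}(a_1,\dots,a_n)=\int_{\ocM_{g;n}}\frac1{\prod(1-a_i\psi_i)}
=\sum\langle\tau_{d_1}\dots\tau_{d_n}\rangle\,a_1^{d_1}\dots a_n^{d_n}.
\end{equation}
Here and below such sums run over $d_1+\dots+d_n=3g-3+n$.

Witten's conjecture~\cite{W} came from the belief that different definitions of
two-dimensional gravity must agree. Its proofs~\cite{K2,OP,M,KL} identify two of
them, intersection theory and matrix models. A third definition, the original
one, is Polyakov's integral over Riemannian metrics~\cite{P}. Distler~\cite{D}
argued in 1990 that {\it Polyakov's gravity with matter of central charge $-2$ is
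Witten's topological gravity}. We prove a precise form of this statement.

Let $\Sigma$ be a compact Riemann surface of genus $g$ with $n$ numbered boundary
circles, endowed with its hyperbolic metric with geodesic boundary. Set
$$
\gamma=\sqrt2,\qquad Q=\frac\gamma2+\frac2\gamma=\frac3{\sqrt2}.
$$
Let $G\sim-\log{\rm dist}$ be the Neumann Green function of zero mean, and $X$ the
Gaussian free field with covariance $G$. The {\it Liouville measure} $\LF_\Sigma$ is
the law of $\phi=X+c$, where $c\in\R$ has density $e^{-Q\chi c}$. A field $\phi$ has a
total area $A$ and boundary lengths $\ell_1,\dots,\ell_n$. They are the masses of
the measures $\lim\varepsilon^{\gamma^2/2}e^{\gamma\phi_\varepsilon}d{\rm vol}$ and
$\lim\varepsilon^{\gamma^2/4}e^{\gamma\phi_\varepsilon/2}ds$, where $\phi_\varepsilon$
denotes circle or semicircle averages. {\it Polyakov's measure} on pairs
$(\Sigma,\phi)$ is
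\begin{equation}\label{Pol}
\Pi_{g;n}=d\Sigma\cdot\det\Delta_D\cdot({\det}'\Delta_N)^{-1/2}\,\LF_\Sigma(d\phi),
\qquad d\Sigma=({\det}'\Delta_2)^{1/2}\,d{\rm vol}_{\rm WP}.
\end{equation}
The determinants are zeta-regularized. The operators $\Delta_D,\Delta_N$ are the
Dirichlet and Neumann Laplacians, $\Delta_2$ acts on quadratic differentials on the
double of $\Sigma$, and $d{\rm vol}_{\rm WP}$ is the volume of the Weil--Petersson
metric on the $(6g-6+3n)$-dimensional moduli space of $\Sigma$. The three factors
in~(\ref{Pol}) represent the ghosts, the matter and the Liouville field, of
central charges $-26$, $-2$ and $28$. For $\mu>0$, let $Z_{g;n}(\ell;\mu)\,d\ell$ be the
law of $(\ell_1,\dots,\ell_n)$ under $e^{-\mu A}\Pi_{g;n}$.

\begin{theorem}\label{main}
For all $g,n$ as above there is a constant $0<C_{g;n}<\infty$ such that
$$
Z_{g;n}(\ell;\mu)=C_{g;n}\sum\langle\tau_{d_1}\dots\tau_{d_n}\rangle
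\prod_{i=1}^n\left(\frac{\ell_i}{\sqrt\mu}\right)^{d_i}K_{d_i}(\ell_i\sqrt\mu),
$$
where $K_d$ is the modified Bessel function. In particular, the path integral
converges.
\end{theorem}

For example, denoting the product of Bessel factors by $[d_1\dots d_n]$, we have
\begin{align*}
Z_{0;3}&\propto[000],\qquad Z_{1;1}\propto[1],\qquad Z_{1;2}\propto[02]+[11]+[20],\\
Z_{2;2}&\propto5[05]+15[14]+29[23]+29[32]+15[41]+5[50].
\end{align*}
We do not compute $C_{g;n}$, which depends on the normalization of~(\ref{Pol}).
Since the products are linearly independent and
$\langle\tau_0^{n-1}\tau_{3g-3+n}\rangle=1/(24^gg!)$, the path integral nevertheless
determines every intersection number.

In the physics literature the theory with $c=-2$ was solved by replacing the path
integral with a matrix model~\cite{KM,EK}. The path integral itself was
constructed on closed surfaces of higher genus by Guillarmou, Rhodes and
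Vargas~\cite{GRV}, who proved its convergence for bosonic matter. Ang, Remy and
Sun~\cite{ARS2} obtained exact results for the annulus, where the moduli space
has dimension one and a Laplace transform can be inverted; see also~\cite{DHTY}.
Baverez and Jego~\cite{BJ} related conformal welding to the factorization into
matter, Liouville field and ghosts. We know of no published proof of an exact
formula for Polyakov's integral in arbitrary genus.

In the ELSV formula~\cite{ELSV}, on which the proof of Kazarian and
Lando~\cite{KL} rests, the polynomial~(\ref{F}) is the leading part of a Hurwitz
number, and $a_i$ is the number of sheets meeting at the $i$th pole. We construct
a random surface made of $n$ pieces whose {\it areas} have the joint
density~(\ref{F}), and prove that its law is Polyakov's measure. We rely on
\begin{itemize}
\item Kontsevich's formula for the volumes of spaces of ribbon graphs~\cite{K2};
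\item the conformal welding of simply connected random surfaces, due to
Sheffield~\cite{Sh} and Ang, Holden and Sun~\cite{AHS1,AHS2};
\item the formula of Zograf and Takhtajan for the variation of
determinants~\cite{ZT}.
\end{itemize}
The main step is an analogue of Kirchhoff's theorem on electrical networks
(Sec.~2.4), which holds because all ribbon graphs enter Kontsevich's formula with
the same weight. It turns a second order equation for the law of the conformal
structure into a first order system, whose only solution is~(\ref{Pol}). The
proof occupies Sec.~2. Section~3 contains two auxiliary computations and a check
of the answer.

\section{Proof}

Throughout, measures are $\sigma$-finite, ``const'' is a finite nonzero constant,
and ``length'' and ``area'' are those defined by the field.

\subsection{Liouville fields and quantum disks}

A {\it field} is a distribution given in each conformal chart and transforming by
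$\phi_\zeta=\phi_{\zeta'}+Q\log|d\zeta'/d\zeta|$. The field of Sec.~1 takes this form
after adding $Q\log(ds/|d\zeta|)$. We consider measures on isomorphism classes of
pairs $(\omega,\phi)$, where the {\it conformal data} $\omega$ consist of a surface
with marked points and curves.

Such a measure is {\it free} at a point $p$ if $p$ has a disk or half-disk
neighborhood $B$ with the following property. Given $\omega$ and the field outside
$B$, the field in $B$ is a harmonic function $\mathfrak h$ plus a Gaussian free field
vanishing on $\p B\setminus\p\Sigma$, both with Neumann conditions on $\p\Sigma$. At
such a point one can {\it insert a charge} $q$, that is, weight the measure by the
renormalized exponential $e^{q\phi(p)}$. By Girsanov's theorem this means
multiplying the measure by $e^{q\mathfrak h(p)}$ and a power of the radius of $B$, and
adding to the field $q$ times the Green function of $B$. The operation is
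reversible and independent of $B$. It depends on a local coordinate only through
the derivative at $p$; a boundary charge has weight $q(Q-q)$. We need three
boundary charges:
\begin{itemize}
\item $q=1/\sqrt2$, of weight $1$; inserting it and integrating over $p$ is the same
as choosing $p$ from the length measure;
\item $q=-1/\sqrt2$, of weight $-2$;
\item the {\it critical charge}, of weight $9/8$, which is the limit as $q\uparrow Q/2$
of the charge $q$ divided by $Q-2q$; see Sec.~3.1.
\end{itemize}
A measure has {\it Liouville type} if it is of the form $\nu(d\omega)\LF(d\phi)$,
where $\LF$ is the Liouville measure of the surface with given charges. The field
is then conditionally independent of the curves.

Let $\sD$ be the Liouville measure of the disk modulo ${\rm PSL}_2(\R)$. Let $\sS$ be
the Liouville measure of the strip $S=\{0<\Im w<\pi\}$ with critical charges at
both ends, modulo translations. By~\cite[Sec.~2]{AHS2} and Sec.~3.1, the
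two-pointed quantum disks of weights $1$, $2$, $4$ of~\cite{DMS,AHS1} are, up to
constants, $\sS$; $\sD$ with two points chosen by length; and $\sD$ with two points
chosen from the invariant measure $dx\,dy/(x-y)^2$. We use the following facts.

\smallskip
{\bf(A)} \cite[Theorem~2.2]{AHS1}. Cut $\sD$ along an independent chord with law
$$
\lambda_0=\int\frac{dx\,dy}{(x-y)^2}\,\SLE_2^{x,y}.
$$
Up to a constant, the result is two copies of $\sD$ glued by length along arcs
whose positions and common length are distributed by Lebesgue measure. Likewise,
two copies of $\sS$ glued along a whole side form $\sD$ with two points chosen by
length, joined by an independent simple curve.

{\bf(B)} \cite[Sec.~7]{AHS1}, \cite{AG}, with the variance computed in~\cite{ARS1}.
Under $\sS$, the lengths $\ell,L$ of the two sides and the area $a$ have density
$$
\const\cdot\ell L\,a^{-3}e^{-(\ell^2+L^2)/4a}.
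$$
This is the mass of planar Brownian excursions of duration $a$ in a quadrant from
$(\ell,0)$ to $(0,L)$. Under $\sD$ with one point chosen by length, the length and
the area have density $\const\cdot La^{-3}e^{-L^2/4a}$.

{\bf(C)} \cite[Theorems~1.3, 1.4]{Sh}. A free field gives the same length to the
two sides of an independent $\SLE_2$ arc. Such arcs are conformally removable, so
gluing by length recovers the conformal structure.

\subsection{Gluing strips along ribbon graphs}

A {\it stemmed graph} $\Gamma$ is a connected ribbon graph of genus $g$ with $n$
numbered faces, having one univalent vertex $p_i$ in the $i$th face, all other
vertices being trivalent. The edge at $p_i$ is its {\it stem}. Given edge lengths
$l_e$, the boundary of the $i$th face is a path from $p_i$ to $p_i$, of some length
$L_i$. Disintegrate $\sS=\int\sS_L\,dL$ over the length of the upper side, and glue
to this path the upper side of a strip sampled from $\sS_{L_i}$. The lower sides
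close up into $n$ boundary circles, marked by the points $p_i$. We obtain a measure
$$
\sW=\sum_\Gamma\int\prod_e dl_e\;\sS_{L_1}\times\dots\times\sS_{L_n}.
$$

\begin{proposition}\label{areas}
Under $\sW$, the boundary lengths $\ell_i$ and the areas $a_i$ of the faces have density
\begin{equation}\label{dens}
\const\cdot F_{g;n}(a_1,\dots,a_n)\prod_{i=1}^n\frac{\ell_i}{a_i}\,e^{-\ell_i^2/4a_i}.
\end{equation}
In particular, the areas have density $\const\cdot F_{g;n}$, and $e^{-A}\sW$ is finite.
\end{proposition}

\begin{proof}
Kontsevich's formula~\cite{K2} says that the perimeters of a trivalent ribbon graph,
taken with the measure $\sum|{\rm Aut}|^{-1}\prod dl_e$, have density
$\const\cdot\sum\langle\tau_{d_1}\dots\tau_{d_n}\rangle\prod L_i^{2d_i}/d_i!$.
Choosing the position and the length of a stem replaces $L^{2d}/d!$ with
$\frac12\int_0^Ly^{2d+1}dy/d!=L^{2d+2}/(4(d+1)!)$. It remains to use (B) and
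$$
\int_0^\infty\frac{L^{2d+3}}{(d+1)!}\,e^{-L^2/4a}\,dL=\frac12(4a)^{d+2}.\qedhere
$$
\end{proof}

Denote by $\LF_{\Sigma,p}$ the Liouville measure with charges $1/\sqrt2$ at the points
$p_i$, normalized by the hyperbolic metric. The next proof uses resampling, in the
spirit of~\cite{ASY}.

\begin{proposition}\label{type}
The glued surface has almost surely a unique conformal structure extending that of
the faces, and $\sW=\nu(d\Sigma,dp,d\Gamma)\,\LF_{\Sigma,p}(d\phi)$. The projection
$\bar\nu$ of $\nu$ to the moduli space of pairs $(\Sigma,p)$ is locally finite.
\end{proposition}

\begin{proof}
{\it Step 1: $\sW$ is free at every point, apart from the charges at $p_i$.}
Fix $\Gamma$, and realize each face in $S$ with one corner at a fixed place. The
corresponding term of $\sW$ is obtained from $\sS^n$ by choosing the corners by length
and disintegrating at the value $0$ of the differences of lengths of paired arcs.
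Freeness off $\Gamma$ is therefore clear.

Near $\Gamma$ we compare $\sW$ with one of three models: two copies of $\sD$ glued
along an arc, for an inner point of an edge; two copies of $\sS$ glued along a side,
for $p_i$; and three copies of $\sD$ glued along a tripod, for a trivalent vertex.
By (A), the last model is $\sD$ cut by a chord and then by a second chord starting
on the first one. Thus all three models have Liouville type. The first and the last
have no charge at the point considered, and the second has the charge $1/\sqrt2$.

Surround the preimages of the point in the faces by small half-disks $B_j$, taken
from a fixed countable family. For each germ of an edge leaving $\bigcup B_j$,
record its {\it offset}, the signed length between the places where its two sides
leave the half-disks. Condition on the positions of the corners, the field outside
$\bigcup B_j$, and the offsets. The fields in $B_j$ are then independent free fields
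with their charges and boundary values, conditioned on those linear combinations
of their lengths that the offsets fix. This conditional law is the same function
of the boundary values and offsets for $\sW$ and for the model. Moreover, the law of
these data under $\sW$ is absolutely continuous with respect to their law in the
model. Indeed, free fields are locally mutually absolutely continuous, and adding
bump functions supported outside $\bigcup B_j$ shows that the remaining lengths of
the arcs have a positive joint density.

Hence existence and uniqueness of the conformal gluing pass from the model to $\sW$.
Next, take a small disk or half-disk $U$ in the glued union of the $B_j$, chosen in
terms of the conformal data of this union. In the model, resampling the free field
in $U$ preserves the measure. It changes neither the conformal data, by (C), nor
the data we conditioned on. So it preserves almost every conditional law, and
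therefore preserves $\sW$.

{\it Step 2: freeness determines the law of the field.}
Disintegrate $\sW$ over $\omega=(\Sigma,p,\Gamma)$, using the finiteness of $e^{-A}\sW$.
Write $\phi=2^{-1/2}\sum G(\cdot,p_i)+Y+c$ relative to the hyperbolic metric, where
$Y$ has zero mean. The measures $\sW$ and $\LF_{\Sigma,p}$ are homogeneous under
adding constants, both of degree $k=3g-3+2n>0$ in the area. So the conditional
measure given $\omega$ is $m(dY)\,e^{\gamma kc}dc$, and
\begin{equation}\label{fin}
\int A(Y)^{-k}\,m(dY)<\infty,
\end{equation}
where $A(Y)$ is the area for $c=0$. By Step~1 there is a finite cover of $\Sigma$ by
round disks and half-disks $U_j$ such that $m$, regarded as a measure on
distributions modulo constants, is invariant under Gaussian resampling in each $U_j$.

Resample in all the $U_j$ in turn, and repeat this $r$ times. Do so with the same
noise for $Y$ and for a true free field $X$. The results satisfy
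$Y_r-X_r=R^r(Y-X)$, where $R$ is the product of the harmonic replacements in the
$U_j$. A replacement makes a distribution smooth in $U_j$, and preserves the
property of being continuous and of class $H^1$ near any given point. Thus
$R(Y-X)\in C(\Sigma)\cap H^1$, and $R:H^1\to C(\Sigma)$ is bounded by the closed graph
theorem. On $H^1/\R$, the operator $R$ is a product of orthogonal projections whose
images have zero intersection, so $R^r\to0$ strongly~\cite{H}. Therefore
$Y_r-X_r\to0$ uniformly, modulo constants.

Each $X_r$ is a free field. Fatou's lemma and~(\ref{fin}) now show that $m$ is
finite. Being invariant, it is then a multiple of the law of $X$. Finally,
$\bar\nu$ is locally finite because $\LF_{\Sigma,p}[e^{-A}]$ is locally bounded away
from zero.
\end{proof}

It remains to find $\bar\nu$.

\subsection{Slits}

We regard the growth of a slit as a motion in moduli space, as in~\cite{Du}. Near
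$\p\Sigma$, let $w$ be the analytic continuation of hyperbolic arclength, with
$\Im w>0$ in $\Sigma$. Removing the slit $[u,u+2i\sqrt t]$ at a boundary point $u$
gives a new bordered surface, whose arclength coordinate near $u$ is
$$
w+t\left(\frac2{w-u}+b_0+b\,(w-u)+\dots\right)+o(t).
$$
Let $\delta_u$ be the derivative at $t=0$, all other points and their local
coordinates being carried along. On a moduli space of surfaces with a boundary
point $x$ and other marks we get two vector fields. The field $\p$ moves $x$ at unit
speed. The field $T$ is $\delta_x$, with $x$ following the tip of the slit. If $f$ has
weight $\Delta$ at $x$, and $d=x-u$, then by definition
\begin{equation}\label{lim}
(T+\Delta b)f=\lim_{u\to x}\left(\delta_uf-\frac2d\,\p f+\frac{2\Delta}{d^2}f\right).
\end{equation}

Let $P(z,x)\,dx$ be the harmonic measure of $\Sigma$ seen from $z$, and $H(x,u)$ the
boundary Poisson kernel. Define $s_D$ and $s_N$ by the expansions
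$$
H(x,u)=d^{-2}+s_D+O(d),\qquad-\tfrac12\p_x\p_uG(x,u)=d^{-2}+s_N+O(d).
$$
Let $m$ be a system of point charges and smooth charges that is {\it neutral}, that
is, of total mass $Q\chi$. The Liouville measure with these charges is the product
of $dc$, a Gaussian probability measure, and a number $E$. In the hyperbolic
normalization $E=\exp\frac12G(m,m)$, with renormalized self-energies. Put $h=Gm$.
We have the variational formulas
\begin{gather}
\delta_uP(z,x)=-2H(x,u)P(z,u),\label{vP}\\
\delta_u\log E=\tfrac12h'(u)^2-Qh''(u)-\tfrac12Q^2,\label{vE}\\
T\log\det\Delta_D=2s_D+\tfrac16,\qquad T\log{\det}'\Delta_N=2s_N+\tfrac16,\label{vdet}\\
{\rm div}\,T=\tfrac{13}6-b\quad\text{with respect to }d\Sigma\,dx.\label{vgh}
\end{gather}
The first is Hadamard's formula. The others are derived in Sec.~3.2.

Substituting~(\ref{vP}) in~(\ref{lim}), with $\Delta=1$, gives
\begin{equation}\label{eqP}
(\p^2+T+b+2s_D)P=0.
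\end{equation}
Now let $m$ contain the charge $q=-1/\sqrt2$ at $x$, and write
$h(u)=-2q\log|u-x|+\tilde h(u)$. Then $\p\log E=q\tilde h'(x)$ and
$\p^2E/E=\frac12\tilde h'^2+q\tilde h''-s_N$. Equations~(\ref{lim}) and~(\ref{vE}) give
$(T-2b)E/E=\frac12\tilde h'^2-(2q+Q)\tilde h''-\frac94$. Since $2q+Q=-q$, we get
\begin{equation}\label{eqE}
(\p^2-T+V)E=0,\qquad V=2b+s_N-\tfrac94.
\end{equation}

All this can also be done in the strip $S$, for $u,x\in\R$. There the new coordinate
is $w+t\coth\frac{w-u}2$, so $b=\frac16$. Put the charge $Q/2$ at both ends,
normalized by the strip coordinate. Neutrality then means that the other charges
have sum zero, and one may take
$G(z,z')=-\log|4\sinh\frac{z-z'}2\sinh\frac{z-\bar z'}2|$. One checks that
$\delta_uG(z,z')=\p_uG(u,z)\,\p_uG(u,z')-1$ and $\p_uG(u,z)=\Re\coth\frac{z-u}2$.
So~(\ref{vE}) holds without its last term, $s_N=-\frac1{12}$, and~(\ref{eqE}) holds with
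\begin{equation}\label{VS}
V=\tfrac14.
\end{equation}

Write $z-x=r+i\theta$. For Brownian motion in $S$ reflected on the upper side, the
Poisson kernel and the boundary Poisson kernel (for $\theta=0$) are
$$
P^+=\frac{\cosh(r/2)\sin(\theta/2)}{\pi(\cosh r-\cos\theta)},\qquad
H^+=\frac{\cosh(r/2)}{4\sinh^2(r/2)}=\frac1{r^2}+\frac1{24}+O(r).
$$
As in~(\ref{eqP}), both are annihilated by $\p^2+T+\frac14$, the coordinate at the
second point being carried along.

Denote a marked surface by $\sigma$, and let $W$ be a Brownian motion of variance $2t$.
The equation $d\sigma=T\,dt+\p\,dW$ cuts the surface along a simple curve, which is
locally an $\SLE_2$ up to a time change and a bounded drift. We call this
{\it unzipping}. In the strip, weight this process by the local martingale
$e^{t/4}P^+$, or by $e^{t/4}H^+$ if $\theta=0$. Girsanov's theorem gives, with a new
Brownian motion $W$,
\begin{equation}\label{sde}
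dr=dW+\left(\frac{\sinh r}{\cosh r+1}-\frac{\sinh r}{\cosh r-\cos\theta}\right)dt,\qquad
d\theta=-\frac{\sin\theta\,dt}{\cosh r-\cos\theta}.
\end{equation}

\begin{lemma}\label{hit}
For $0\le\theta_0<\pi$, the diffusion~{\rm(\ref{sde})} reaches $(0,0)$ in finite time
almost surely.
\end{lemma}

\begin{proof}
The drift of $r$ points towards $0$, and $\theta$ does not increase. So as long as it
lives, the process keeps returning to the set $|r|\le1$, $\theta\le\theta_0$. From
there it reaches any given neighborhood of the origin within a bounded time with
probability bounded below. Near the origin, $r^2+\theta^2$ has drift $-2+o(1)$, so the
origin itself is then reached within a bounded time with probability bounded
below.
\end{proof}

\subsection{Kirchhoff's identity}

Consider chords $\eta$ of $S$ with both ends on the upper side. A chord cuts off a
disk $D_\eta$. The rest is mapped to $S$ by a conformal map of the form
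$w\pm\tau+o(1)$ at $\pm\infty$, where $\tau$ is the time needed to unzip $\eta$. Put
$\lambda=e^{\tau/4}\lambda_0$ on these chords, and orient $\eta$ as a part of $\p D_\eta$.

\begin{lemma}\label{chord}
{\rm1.} Cutting $\sS$ along a chord with law $\lambda$ gives, up to a constant, $\sS$ and
$\sD$ glued along arcs with Lebesgue positions and length, the arc of $\sS$ lying on
its upper side.

{\rm2.} Let $f+if^*$ be holomorphic in $S$ and continuous on its closure, ends
included. Then $\int\lambda(d\eta)\,|\int_\eta df^*|^2\le\const\int_S|\nabla f|^2$ and
$$
f(z)-\int_\R P^+(z,x)f(x)\,dx=\const\int\lambda(d\eta)\,1_{z\in D_\eta}\int_\eta df^*.
$$
\end{lemma}

\begin{proof}
In (A), choose by length two boundary points on the same side of the chord, and
change their charges to critical ones. This raises each weight by $1/8$. At each of
the two points, the local coordinates $e^{\mp w}$ of the whole strip and of the
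remaining piece differ by the factor $e^{-\tau}$. This produces the factor
$e^{\tau/4}$ and proves the first statement.

For the second one, turn the strip over, so that the ends $x<y$ of the chord are
real. Chordal $\SLE_2$ from $x$ to $y$ is the unzipping process weighted by
$1/(4\sinh^2(r/2))$, where $r=y-x$. Weighting it further by $e^{t/4}\cosh(r/2)$
gives~(\ref{sde}) with $\theta=0$. By Lemma~\ref{hit} no mass is lost. Thus the ends
have density $H^+(x,y)$ under $\lambda$, and given the ends the chord is described
by~(\ref{sde}).

Pass to the quadrant by $w\mapsto e^{w/2}$. Now $H^+=(x-y)^{-2}+(x+y)^{-2}\le2(x-y)^{-2}$,
and the inequality follows from Douglas's formula for the Dirichlet integral,
applied to the even extension of $f^*$ to the half-plane.

Next we find the probability that $z\in D_\eta$, adapting formulas of
Schramm~\cite{Sc} and Kenyon~\cite{Ke}. For real $x,y$ set
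$$
N_z(x,y)=\frac{\vartheta-\sin\vartheta\cos\vartheta}{\pi(x-y)^2},\qquad
\vartheta=\arg\frac{z-y}{z-x}\in(-\pi,\pi),
$$
and let $J(x,y)=(x-y)^{-2}+\epsilon(N_z-N_{-\bar z})(x,y)$, where $\epsilon^2=0$. In the
half-plane we have
\begin{equation}\label{vJ}
\delta_uJ(x,y)=-2J(x,u)J(u,y).
\end{equation}
To check the coefficient of $\epsilon$, write $\vartheta=\vartheta_1+\vartheta_2$ for the
pairs $(x,u)$ and $(u,y)$, and use
$\sin2\vartheta_1+\sin2\vartheta_2-\sin2\vartheta=4\sin\vartheta_1\sin\vartheta_2\sin\vartheta$
together with
$$
\sin\vartheta=\frac{(y-x)\Im z}{|z-x||z-y|},\qquad
\delta_u\vartheta=\frac{2(y-x)\Im z}{|z-u|^2(y-u)(u-x)}.
$$
A slit of the quadrant at $u$ is a pair of slits of the half-plane at $\pm u$. Since
$J(-x,-y)=J(x,y)$, the kernel $J(x,y)+J(x,-y)=H^++\epsilon N^+$ satisfies~(\ref{vJ})
in the quadrant. Also, $N^+$ is antisymmetric and vanishes on the diagonal. The
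derivation of~(\ref{eqP}) therefore gives the same equation for $N^+$ as for $H^+$.

Hence $N^+/H^+$ is a bounded martingale for the diffusion~(\ref{sde}). As the tip
approaches $y$, the interval $[x,y]$ shrinks to a point. Its harmonic measure
$\vartheta/\pi$ seen from $z$ tends to $1_{z\in D_\eta}$, and that seen from $-\bar z$ tends
to $0$. So the martingale tends to $1_{z\in D_\eta}$, and the ends of the chords enclosing
$z$ have density $N^+(x,y)$, which is integrable on $0<x<y$.

The substitution $y\mapsto1/(x-y)$ and the symmetry $\vartheta\mapsto\pi-\vartheta$ give
$\int_\R N_z(x,y)\,dy=\Re(z-x)^{-1}$. By antisymmetry, the integral on the right-hand
side of the statement equals, up to sign,
$$
\int_0^\infty f^*(x)\int_0^\infty N^+(x,y)\,dy\,dx
=\int_0^\infty f^*(x)\;d\log\left|\frac{x+z}{x-z}\right|.
$$
The logarithm is half the boundary value of the Green function of the quadrant with
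the Neumann condition on the real axis and the Dirichlet condition on the imaginary
one. Green's formula completes the proof.
\end{proof}

For $z\in\Sigma\setminus\Gamma$, let $P_\Gamma(z,x)\,dx$ be the measure $P^+(z,x)\,dx$ of
the face containing $z$. It is the exit law on $\p\Sigma$ of Brownian motion reflected
on $\Gamma$. Kirchhoff's theorem says that the current in a network is the average of
the currents in its spanning trees. Here is its analogue.

\begin{theorem}\label{kir}
For $\bar\nu$-almost every $(\Sigma,p)$ and almost every $z$,
$$
\int P_\Gamma(z,\cdot)\,\nu(d\Gamma\mid\Sigma,p)=P(z,\cdot).
$$
\end{theorem}

\begin{proof}
Let $f$ be a harmonic function on $\Sigma$, smooth up to the boundary, with Dirichlet
integral at most $1$, depending measurably on $(\Sigma,p)$. Let $\beta(\Sigma,p,z)$ be
bounded and measurable. By Lemma~\ref{chord}.2,
\begin{equation}\label{dc}
\sW\Big[e^{-A}\!\int_\Sigma\beta\,(f-P_\Gamma f)\,dA\Big]
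=\const\cdot\sW\Big[e^{-A}\!\int\lambda(d\eta)\int_{D_\eta}\beta\,dA\int_\eta{*df}\Big],
\end{equation}
where $\eta$ runs over the chords of all faces. Absolute convergence is checked below.

Adding $\eta$ to $\Gamma$ gives a graph $\Gamma^+$ with one more face $D$, which has no
stem. By Lemma~\ref{chord}.1 the edge lengths of $\Gamma^+$ are distributed by Lebesgue
measure, the face $D$ is filled by $\sD$, and the other faces by $\sS$. This
description does not depend on which edge of $\Gamma^+$ was the chord.

Conversely, any edge separating $D$ from another face can serve as the chord, unless
it is a loop. A loop at a trivalent vertex bounds a monogon, which has no stem and
must be $D$. So the graphs that occur are those in which $D$ is not a monogon, and
each occurs once for every edge $e$ separating $D$ from another face. For each of them
$$
\sum_e\int_e{*df}=\int_{\p D}{*df}=0,
$$
since edges with $D$ on both sides cancel and $*df$ is closed. Hence~(\ref{dc}) vanishes.

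For absolute convergence, by the Cauchy--Schwarz inequality, Lemma~\ref{chord}.2 and
$\sW[Ae^{-A}]<\infty$, it suffices that $A(D)e^{-A}$ be integrable for each $\Gamma^+$.
By (B), each face of perimeter $L$, including $D$, then contributes $O(L^{-1}e^{-L/2})$.
For $D$, bound $L^{-1}$ by $(l_el_{e'})^{-1/2}$, using two distinct edges. For any other
face, bound it by $l_{\rm stem}^{-2/3}l_e^{-1/3}$. Every edge gets a total exponent
greater than $-1$, so the integral converges.

By Proposition~\ref{type}, integrating $e^{-A}dA(z)$ over the field gives a positive
density in $z$ that does not depend on $\Gamma$. Since $\beta$ is arbitrary, the average
of $P_\Gamma f(z)$ is $f(z)$. A countable dense family of functions $f$ gives the theorem.
\end{proof}

\subsection{Reduction to a first order system}

The equation $d\sigma=-T\,dt+\p\,dW$ is the time reversal of unzipping, and we call it
{\it zipping}. It comes with conformal maps $j_t$ of the initial surface onto the
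complement of a slit in the surface $\sigma_t$. Let $\LF_\sigma$ be the Liouville
measure with the charge $-1/\sqrt2$ at $x$ and given charges at the other marks,
normalized by coordinates that are carried along. The following is Sheffield's
reverse coupling~\cite{Sh}, in the form given to it for the half-plane by
Ang~\cite{A}.

\begin{lemma}\label{zip}
Let $\tau$ be a bounded stopping time before which the zipping process stays in a
compact set. Then
$$
\LF_{\sigma_0}={\mathbb E}\left[e^{\int_0^\tau V\,dt}\;j_\tau^*\,\LF_{\sigma_\tau}\right].
$$
On the right-hand side, the path $(\sigma_t)$ is a function of the pulled back field: it
is obtained by gluing the two sides of $x$ by length. The same holds in the strip with
critical charges at the ends, normalized by the strip coordinate, with $V=\frac14$.
\end{lemma}

\begin{proof}
Both sides are homogeneous of the same degree under adding constants. Weight them by
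$e^{(\phi,m)}$, where $m$ is smooth, is supported in the interior, and makes the system
neutral, and divide by $dc$. The total masses agree, since $e^{\int V}E$ is a bounded
martingale by~(\ref{eqE}). As $m$ varies, these Laplace transforms determine the measures.

In a chart around $x$ and for a short time, the pair consisting of the slit and the
field is locally absolutely continuous with respect to the pair in (C). This and the
Markov property give the second statement. In the strip, the argument applies to the
end charges $Q/2$ by~(\ref{VS}). These can be replaced by critical charges on both
sides, since the weights are equal.
\end{proof}

We now build a measure invariant under zipping. Add to the marks an interior point $z$
and a nonzero tangent vector $v$ at it, with the conformally invariant measure
$d\xi=d^2z\,d^2v/|v|^4$. Put at $z$ the charge $Q\chi-(n-1)/\sqrt2$, normalized by $v$.

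{\it Step 1: the strip.} Fix $x=0$, so that $\sigma=(z,v)$. Let ${\mathbb P}_\sigma$ be the
law of the curve $\eta$ described by~(\ref{sde}), and set
$$
\sN_S=P^+(\sigma)\,d\xi\;\LF_\sigma(d\phi)\;{\mathbb P}_\sigma(d\eta).
$$
Cutting along $\eta$ and gluing by length at $x$ are mutually inverse operations, which
define a local flow. {\it This flow preserves $\sN_S$.} Indeed, on the event that
unzipping stays in a given compact set up to time $t$, the measure $\sN_S$ equals
$$
d\xi(\sigma_0)\;{\rm Wiener}(dW)\;e^{t/4}P^+(\sigma_t)\;\LF_{\sigma_0}(d\phi)\;
{\mathbb P}_{\sigma_t}(d\eta'),
$$
where $\eta'$ is the rest of the curve. For fixed $W$, the map $\sigma_0\mapsto\sigma_t$
preserves $d\xi$. Take $\sigma_t$ as the variable and reverse the time in $W$.
Lemma~\ref{zip} then turns the integral of $e^{t/4}\LF_{\sigma_0}$ into $\LF_{\sigma_t}$,
restricted to the fields whose zipping stays in the compact set up to time $t$. It
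remains to exhaust the state space by compact sets.

{\it Step 2: the glued surface.} The measure $\sN_S$ is $\sS$ with additional marks, two
additional charges and a curve. Use it in place of $\sS$ for the first face in the
definition of $\sW$. The flow does not change lengths on the upper side, so it preserves
the glued measure.

Now measure time by the hyperbolic coordinate $w_\Sigma$ instead of the strip coordinate
$w_S$. This multiplies both $dt$ and the invariant measure by $|dw_\Sigma/dw_S|^2$ at $x$.
The charge at $x$ has weight $-2$, so this factor just converts it to the hyperbolic
normalization. By Proposition~\ref{type}, the invariant measure is
$$
\sN=\nu(d\Sigma,dp,d\Gamma)\;P_\Gamma(z,x)\,dx\,d\xi\;\LF_\sigma(d\phi)\;{\mathbb P}(d\eta).
$$
Here $\sigma=(\Sigma,p,z,v,x)$, the point $x\ne p_1$ lies on the first boundary circle, and
${\mathbb P}$ is a probability measure depending only on the conformal data.

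The system of charges is neutral, so we may divide $\sN$ by $dc$. Let $E(\sigma)$ be
normalized by the hyperbolic metric at the points $p_i$. By Theorem~\ref{kir}, the law of
$\sigma$ is the locally finite measure $E\rho$, where
$$
\rho=\bar\nu(d\Sigma,dp)\;P(z,x)\,dx\,d\xi.
$$

{\it Step 3: the equation for $\rho$.} Let time run in the direction of zipping. The past
of $\sigma_t$ is determined by $\sigma_0$ and $\eta$, and its future by $\sigma_0$ and $\phi$.
Since $\eta$ and $\phi$ are independent given $\sigma_0$, the process is Markov. By
Lemma~\ref{zip}, it is the diffusion with generator
$$
{\mathcal L}f=E^{-1}\Big(\p^2-T+V-\sum b_i\Big)(Ef),
$$
killed when it leaves all compact sets. Here $b_i$ is the rate at which $T$ dilates
arclength at $p_i$; it appears because the coordinates at $p_i$ are no longer carried
along. Denote the semigroup by $e^{t\mathcal L}$.

We claim that $\int{\mathcal L}f\cdot E\,d\rho=0$ for every smooth $f$ with compact support.
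Choose a compact set $K$ containing the support in its interior. By Lemma~\ref{hit},
when we follow an orbit into the past, $z$ and $x$ become separated from the rest of the
surface by a half-annulus whose modulus tends to infinity. Hence every orbit meeting $K$
has a first entrance into $K$, which takes place on $\p K$. Let $\iota$ be the intensity of
these entrances per unit time, a measure on $\p K$. By stationarity and the strong Markov
property,
$$
\int F\cdot E\,d\rho=\int_0^\infty\iota(e^{t\mathcal L}F)\,dt
$$
for every bounded $F$ supported in $K$, with absolute convergence. For $F={\mathcal L}f$,
the integral over $[0,t]$ is $\iota(e^{t\mathcal L}f)$, since $f$ vanishes on $\p K$. Taking
$F=|f|$ shows that this quantity tends to zero along a sequence $t\to\infty$. The claim
follows.

Write $\bar\nu=U\,d\Sigma\prod dp_i$, where $U$ is a distribution. By~(\ref{vgh}), the
divergence of $T$ with respect to $d\Sigma\prod dp_i\,dx\,d\xi$ is
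$\frac{13}6-b+\sum b_i$. The claim therefore reads
$$
\left(\p^2+T+b+s_N-\tfrac1{12}\right)(UP)=0.
$$
The distribution $U$ does not depend on $x$. Subtracting~(\ref{eqP}) and
using~(\ref{vdet}), we obtain
$$
TU=\left(2s_D-s_N+\tfrac1{12}\right)U
=U\cdot T\log\left(\det\Delta_D\,({\det}'\Delta_N)^{-1/2}\right).
$$

As $x$ varies, the vectors $\delta_x$ span the tangent space of the moduli space of pairs
$(\Sigma,p)$. Indeed, a cotangent vector is a real quadratic differential on the double
with at most simple poles at the $p_i$, and its pairing with $\delta_x$ is a fixed multiple
of its value at $x$. The moduli space is connected. Hence $U$ is a constant multiple of
$\det\Delta_D\,({\det}'\Delta_N)^{-1/2}$, and we have proved

\begin{theorem}\label{weld}
After forgetting the graph, the measure $\sW$ is a constant multiple of Polyakov's measure
$\Pi_{g;n}$ with one point chosen by length on each boundary circle.
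\end{theorem}

To forget the points, divide~(\ref{dens}) by $\prod\ell_i$. Then multiply by
$e^{-\mu\sum a_i}$ and use
$$
\int_0^\infty a^{d-1}e^{-\mu a-\ell^2/4a}\,da
=2\left(\frac\ell{2\sqrt\mu}\right)^dK_d(\ell\sqrt\mu).
$$
Since $\sum d_i$ is fixed, the powers of $2$ go into the constant. Theorem~\ref{main}
follows.

\section{Odds and ends}

The facts in Secs.~3.1 and~3.2 are known in various forms. We derive them in the
normalization used above, because the proof depends on the exact constants.

\subsection{The critical charge}

Represent a half-disk around $p$ as a half-strip. After inserting the charge $q$, the
averages of the field over vertical segments form a Brownian motion of variance $2t$ with
drift $-\alpha$, where $\alpha=Q-2q>0$. The lateral part of the field does not depend on $q$.
By Williams's decomposition, the height $M$ of the maximum above the starting value has
density $\alpha e^{-\alpha M}$. Before the maximum the process has drift $+\alpha$, and after
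it the process is conditioned to stay below the maximum.

Divide by $\alpha$ and let $\alpha\to0$. In the limit, $M$ is distributed by Lebesgue
measure, the first part is a Brownian motion run until it hits the maximum, and the second
part is the maximum minus a three-dimensional Bessel process. This defines the critical
charge.

The convergence holds when tested against $e^{-l}$ times a bounded function of the field
away from $p$, where $l$ is the boundary length near $p$. Such tests determine the
measure. The length within distance $1$ of the maximum is of order $e^{\gamma M/2}$, so the
tested masses are $O(1+\sup|\mathfrak h|)\,e^{q\mathfrak h(p)}$, uniformly in $\alpha$. By
dominated convergence, the limit inherits independence of the neighborhood, and conformal
covariance with weight $Q^2/4=9/8$.

Finally, the strip with charges $q$ at both ends, divided by $\alpha^2$ and taken modulo
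translations, is a fixed multiple of the quantum disk of weight
$1+\gamma\alpha$~\cite{AHS2}. The latter is defined by the same decomposition at the
maximum~\cite[Definition~2.1]{AHS1}. Letting $\alpha\to0$ identifies $\sS$ with the quantum
disk of weight $1$.

\subsection{The variational formulas}

Let $\hat\Sigma$ be the double of $\Sigma$. Choose a basis $\mu_a$ of harmonic Beltrami
differentials on it that are symmetric under the involution. Let $y_a$ be the corresponding
Bers coordinates, $f^y$ the quasiconformal maps, $v_a=\p f^y/\p y_a$ at $y=0$, and $\varphi_a$
the holomorphic quadratic differentials representing $dy_a$. Write the new coordinate after a
slit at $u$ as $w+t\Psi(w,u)$. Then
$$
\Psi(w,u)-\sum(\delta_uy_a)\,v_a(w)
$$
is a vector field on $\hat\Sigma$. Its $\bar\p$-derivative is $2\pi$ times the delta function at
$u$, minus $\sum(\delta_uy_a)\mu_a$. Hence $\delta_uy_a=2\pi\varphi_a(u)$, and
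\begin{equation}\label{Psi}
\Psi(w,u)=-2\pi R_2(u,w)+2\pi\sum\varphi_a(u)v_a(w).
\end{equation}
Here $R_k(z,z')\sim1/(\pi(z-z'))$ is the Green kernel of $\bar\p$ on $k$-differentials. The
formula of Zograf and Takhtajan~\cite{ZT}, see also~\cite{MT}, reads
\begin{equation}\label{ZT}
\frac{\p\log{\det}'\Delta_k}{\p y_a}=\int_{\hat\Sigma}\Theta_k\mu_a,\qquad
\Theta_k(z)=\big(k\p_{z'}+(k-1)\p_z\big)
\Big(R_k(z,z')-\frac1{\pi(z-z')}\Big)\Big|_{z'=z},
\end{equation}
where the derivative is holomorphic and $z$ is a Fuchsian coordinate. Near $\p\Sigma$ we may
take $z=e^w$.

{\it Equation~{\rm(\ref{vdet})}.} The Dirichlet and Neumann Green functions are the odd and even
parts of that of $\hat\Sigma$. So the two kernels defining $s_D$ and $s_N$ are $L-B$ and $L+B$.
Here $L=\pi\p_{z'}R_1$ is the Schiffer kernel, and $B$ is the smooth kernel obtained in the same
way after reflecting the second argument. Since $e^{x+u}/(e^x-e^u)^2=d^{-2}-\frac1{12}+O(d)$, we
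have $\pi\Theta_1=\frac12(s_D+s_N)+\frac1{12}$. A real variation is twice the holomorphic one, so
(\ref{ZT}) gives $T\log{\det}'\Delta_{\hat\Sigma}=4\pi\Theta_1$, which is the sum of the two
equations~(\ref{vdet}).

Their difference is the same regularized trace with the involution inserted, and $4B=2(s_N-s_D)$
takes the place of $4\pi\Theta_1$. The only other term is a heat trace on $1$-forms twisted by the
involution. It is concentrated along the fixed circles and expands in half-integer powers of the
heat parameter, so it has no constant term.

{\it Equation~{\rm(\ref{vgh})}.} This is a form of the Virasoro covariance of the ghost
determinant; compare~\cite{K1}. Let $\Psi^0=\Psi-2/(w-u)$. Then
$T=2\pi\sum\varphi_a(x)\p_{y_a}+\Psi^0(x,x)\p$ and $b=\p_w\Psi^0$. For the measure $dy\,dx$ we get
\begin{equation}\label{div}
{\rm div}\,T+b=2\pi\sum\p_{y_a}\varphi_a(x)+(2\p_w+\p_u)\Psi^0\big|_{w=u=x}.
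\end{equation}
In a Fuchsian coordinate, the right-hand side makes sense at every point of $\hat\Sigma$ and is
holomorphic. By~(\ref{Psi}), it is the quadratic differential
$$
\Omega=2\pi\sum\p_{y_a}\big(\varphi_a\circ f^y\cdot(\p_zf^y)^2\big)-2\pi\Theta_2.
$$
The sum pairs to zero with every $\mu_{a'}$, because
$\int\varphi_a\circ f^y\,(\p_zf^y)^2\mu_{a'}=\delta_{aa'}$ for all $y$. So~(\ref{ZT}) gives
$\Omega=-2\pi\sum\varphi_a\int\Theta_2\mu_a=-T\log({\det}'\Delta_2)^{1/2}$.

In the arclength coordinate, the Fuchsian singular part of $\Psi$ is
$$
\frac{2e^{2u-w}}{e^w-e^u}=\frac2{w-u}-3+\frac{13}6(w-u)+\dots,
$$
so~(\ref{div}) equals $\Omega+\frac{13}6$. The Weil--Petersson metric is stationary to first order
at the origin of Bers coordinates. This proves~(\ref{vgh}).

{\it Equation~{\rm(\ref{vE})}.} For smooth neutral $m$, the number $\frac12G(m,m)$ is the maximum of
$$
\int f\,dm-\frac1{4\pi}\int_\Sigma\big(|\nabla f|^2+Q\,{\rm Scal}\cdot f\big)\,d{\rm vol},
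$$
attained at $f=h$. Pass to the double, and represent $\delta_u$ by a smooth variation of the
hyperbolic metric that is conformal away from $u$. A conformal variation $2\varpi$ of the metric
changes the maximum by $-Q\int\varpi\,dm$ plus a multiple of $\int\varpi\,d{\rm vol}$. The first
term is absorbed by carrying the coordinates along. The second vanishes, since the hyperbolic area
is fixed. The traceless part of the variation pairs with the quadratic differential
$(\p_wh)^2-Q\nabla_w\p_wh$, which is holomorphic near $u$, and contributes twice its value at $u$.

On the geodesic boundary, $\p_wh=h'/2$. Since $h$ has Laplacian $-Q$ away from the charges, we also
have $\nabla_w\p_wh=(2h''+Q)/4$ there. This gives~(\ref{vE}). The case of point charges follows by
approximation.

\subsection{The annulus and the constants}

The unstable case $(g,n)=(0,2)$ provides a check by a different method. For a flat annulus of
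modulus $\tau$, the determinants in Polyakov's measure combine to $\tau\eta(2i\tau)^3d\tau$, where
$\eta$ is now Dedekind's function. By~\cite{ARS2}, the characteristic function of
$\log(\ell_1/\ell_2)$ at fixed $\tau$ is
$$
\frac{\pi s/2}{\sinh(\pi s/2)}\,e^{-\pi\tau s^2/2}.
$$
Jacobi's identity for $\eta^3$ gives
$\int\eta(2i\tau)^3e^{-\pi\tau s^2/2}d\tau=\const/\cosh(\pi s/2)$. Differentiating in $s^2$ supplies
the factor $\tau$, so the integral over $\tau$ is $\const/\cosh^2(\pi s/2)$. This is the Fourier
transform of $y/\sinh y$. Thus, for $\mu=0$,
$$
Z_{0;2}=\const\cdot\frac{\log(\ell_1/\ell_2)}{\ell_1^2-\ell_2^2}.
$$
The same function is obtained from~(\ref{dens}) with the usual convention $F_{0;2}=1/(a_1+a_2)$.

We expect that $C_{g;n}=C\,C_1^gC_2^n$ for some constants $C,C_1,C_2$, but we have not proved
this. A proof should come from comparing the two measures of Theorem~\ref{weld} near the boundary of
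the moduli space. It would show that, after a rescaling, the sum of Polyakov's integrals over all
topological types is itself governed by the KdV hierarchy.

\end{document}
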